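# ON SIMPLE PRODUCTS OF MODULES OVER THE QUIVER HECKE ALGEBRA

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a product of dual canonical basis elements of symmetric Kac–Moody type belongs to the basis, up to a power of $q$, if and only if all products of two of its factors do. We also obtain the corresponding simplicity criterion for the affine Hecke algebra of type $A$ at a root of unity.

## 0. Introduction and general notations.

**0.1.** Our purpose is to prove that the simplicity of a convolution product of simple modules over a symmetric quiver Hecke algebra can be tested on pairs of factors. Let $\mathbf B^*$ be the dual canonical basis attached to a symmetric Kac–Moody algebra $\mathfrak g$. Berenstein and Zelevinsky conjectured, for $\mathfrak g$ of type $A$, that $b_1b_2\in q^{\mathbb Z}\mathbf B^*$ whenever $b_1,b_2\in\mathbf B^*$ $q$-commute [BZ]. Such a statement would imply that
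$$b_1b_2\cdots b_r\in q^{\mathbb Z}\mathbf B^*\iff b_jb_k\in q^{\mathbb Z}\mathbf B^*\quad\forall j<k.\tag{a}$$
Leclerc disproved the conjecture [L]. He found elements which are not *real*, i.e. whose square is not in $q^{\mathbb Z}\mathbf B^*$. We prove that (a) holds nevertheless, for every symmetric $\mathfrak g$ and with no condition on the factors (Theorem 1.5).

The closest earlier result is Hernandez's pairwise criterion for tensor products over a quantum affine algebra whose parameter is not a root of unity [H]. By [HL] it gives (a) in types $A$, $D$, $E$. For general $\mathfrak g$, to our knowledge, (a) was known only when at most two factors are not real, as a consequence of [KKKO]. The same restriction occurs in the direct proof of Gurevich and Mínguez for $p$-adic $GL_n$, who expect that other methods are needed to remove it [GM]. Our proof does not use [H]. It does use that the Cartan matrix is symmetric and that the ground field has characteristic zero.

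The proof has three steps. It suffices to treat three factors. If their product is not simple, it has a non-scalar endomorphism $\psi$. First we attach to $\psi$ a face of a Newton polytope, on which the convolution of the three factors becomes a tensor product of vector spaces. Next we show that the operators which $\psi$ induces on each factor carry an action of a connected algebraic group. Finally, a Casimir element of this group gives a non-scalar endomorphism of a product of two factors.

Several tools are borrowed. The $R$-matrices are those of [KKK] and [KKKO]. The functor $F$ lifts the Feigin homomorphism (see [B]), and the elements $[u,p]$ are thick diagrams as in [KLMS]. The Gauss decomposition in Section 4 is analogous to the one for Yangians [GTW]. Section 5 is a variant of results of Kashiwara, Kim, Oh and Park [KKOP1, KKOP2].

Section 1 contains reminders and the statement of the theorem. Sections 2–4 study $F$ and its faces. Sections 5–6 construct the face attached to $\psi$, and Section 7 constructs the group. The theorem is proved in Section 8. One computation is postponed to Section 9.

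**Contents.**

1. The quiver Hecke algebra.
2. The functor $F$.
3. Leading terms.
4. Faces.
5. The determinantial module.
6. The face attached to an endomorphism.
7. The group $G$.
8. Proof of Theorem 1.5.
9. Proof of Proposition 3.2.

**0.2.** The ground field is $\mathbb C$. Fix a finite quiver without loops, with vertex set $I$ and $h_{ij}$ arrows from $i$ to $j$. Put $a_{ij}=2\delta_{ij}-h_{ij}-h_{ji}$ and
$$Q_{ii}=0,\qquad Q_{ij}(x,x')=(x'-x)^{h_{ij}}(x-x')^{h_{ji}}\quad(i\ne j).$$
Let $\mathfrak g$ be the Kac–Moody algebra of $(a_{ij})$. We identify $\beta\in\mathbb N^I$ with $\sum\beta_i\alpha_i$. Integer vectors and matrices are ordered lexicographically, and $\operatorname{sgn}(0)=0$. The symbol $O(z^{-1})$ denotes a polynomial in $z^{-1}$ without constant term.

## 1. The quiver Hecke algebra.

**1.1.** Let $R(\beta)$ be the quiver Hecke algebra [KL, R1], with the conventions of [KKKO, §1]. It is generated by idempotents $e(\nu)$, where $\nu$ is a word of content $\beta$, dots $x_k$ and crossings $\tau_k$. We have
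$$\tau_k^2e(\nu)=Q_{\nu_k\nu_{k+1}}(x_k,x_{k+1})e(\nu),\qquad(\tau_kp-s_k(p)\tau_k)e(\nu)=\delta_{\nu_k\nu_{k+1}}\frac{s_k(p)-p}{x_k-x_{k+1}}e(\nu).$$
The braid relation for $\tau_k,\tau_{k+1}$ holds on $e(\nu)$ unless $\nu_k=\nu_{k+2}\neq\nu_{k+1}$. The degree of $x_k$ is $2$ and that of $\tau_ke(\nu)$ is $-a_{\nu_k\nu_{k+1}}$. The elements $\tau_we(\nu)$ form a basis over the polynomials in the dots.

A *module of content* $\beta$ is a finite dimensional graded $R(\beta)$-module. Submodules are graded, and morphisms are homogeneous of any degree. The convolution $\circ$ is exact, and it is commutative in the ungraded Grothendieck ring. Up to shifts, duality fixes the simple modules and reverses convolution [LV, Theorem 2.2].

Let $L(i)$ be the simple module of content $\alpha_i$. Call a module *good* if it is a subquotient of a direct sum of shifted products $L(\nu_1)\circ\cdots\circ L(\nu_d)$. Simple modules are good, and so are products of good modules. Central polynomials of positive degree act by zero on a good module.

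**1.2.** Put $\varphi_ke(\nu)=(1+(x_k-x_{k+1})\tau_k)e(\nu)$ if $\nu_k=\nu_{k+1}$, and $\varphi_ke(\nu)=\tau_ke(\nu)$ otherwise. Up to sign these are the intertwiners of [KKKO, §1.2]. They satisfy the braid relations, and
$$\varphi_k^2e(\nu)=\big(Q_{\nu_k\nu_{k+1}}(x_k,x_{k+1})+\delta_{\nu_k\nu_{k+1}}\big)e(\nu),\qquad\varphi_wx_k=x_{w(k)}\varphi_w.$$
Moreover $\varphi_w\tau_k=\tau_{w(k)}\varphi_w$ if $w(k+1)=w(k)+1$.

The $R$-matrix $\mathsf R:N\circ N'\to N'\circ N$ sends $v\otimes v'$ to $\varphi_w(v'\otimes v)$, where $w$ exchanges the two groups of strands. It is natural, and it is multiplicative in each variable.

Let $N_z=N[z]$, where $x_k$ acts by $x_k+z$. Simultaneous translation of all dots commutes with all the constructions below. For nonzero $N,N'$, let $o(N,N')$ be the order of vanishing at $z=0$ of $\mathsf R:N_z\circ N'\to N'\circ N_z$. Its leading coefficient is a nonzero morphism $r_{N,N'}:N\circ N'\to N'\circ N$. In each variable, $o$ is superadditive for $\circ$ and does not decrease on passing to a subquotient.

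**1.3.** Call a morphism $\mu:Z\circ Y\to Y'$ *faithful* if $Z\neq0$ and $\mu(Z'\circ Y)\ne0$ for every nonzero submodule $Z'\subseteq Z$.

**Lemma.** *Let $\mu$ be faithful.*

*(a) If $\phi:N'\to N\circ Z$ is nonzero, then $(1\circ\mu)(\phi\circ1)\ne0$.*

*(b) If $r_{Y,N}$ is invertible, then $o(Z,N)+o(Y,N)\ge o(Y',N)$.*

*Proof.* Suppose that $\operatorname{Im}\phi\circ Y\subseteq N\circ\operatorname{Ker}\mu$. By [KKKO, Lemma 3.1] there is a submodule $Z'\subseteq Z$ with $\operatorname{Im}\phi\subseteq N\circ Z'$ and $Z'\circ Y\subseteq\operatorname{Ker}\mu$. Then $Z'=0$, which proves (a).

By naturality, $(1\circ\mu)\mathsf R=\mathsf R(\mu\circ1)$ on $(Z\circ Y)_z\circ N$. By (a) the left side has order exactly $o(Z,N)+o(Y,N)$. The right side has order at least $o(Y',N)$. ∎

**1.4.** We use the following two theorems.

(a) Let $C,X$ be simple, and suppose that one of them is real, i.e. has a simple square. Then $C\circ X$ has a simple head, which is the image of $r_{C,X}$ [KKKO, Theorem 3.2].

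(b) The algebra $R(\beta)$ is graded Morita equivalent to the Ext-algebra of a sum of simple perverse sheaves. That algebra is non-negatively graded and semisimple in degree zero, and the self-dual simple modules correspond to its simple modules of degree zero. Their classes form the basis $\mathbf B^*$ of the graded Grothendieck ring [VV, R2].

**1.5. Theorem.** *Let $L_1,\dots,L_r$ be simple modules. Then $L_1\circ\cdots\circ L_r$ is simple if and only if $L_a\circ L_b$ is simple for all $a<b$.*

The proof is completed in Section 8.

**Corollary.** *(a) The equivalence 0.1(a) holds for every symmetric Kac–Moody algebra.*

*(b) Let $M_1,\dots,M_r$ be simple modules over complex affine Hecke algebras of type $GL$ with the same parameter $t\ne0,1$, possibly a root of unity. The module induced from $M_1\otimes\cdots\otimes M_r$ is simple if and only if the module induced from $M_a\otimes M_b$ is simple for all $a<b$.*

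*Proof.* Claim (a) follows from 1.4(b). For (b), let $I$ be the set of eigenvalues of the Bernstein generators on the $M_a$, with an arrow $i\to j$ when $j=ti$. Finite dimensional modules with eigenvalues in $I$ are equivalent to ungraded finite dimensional quiver Hecke modules with nilpotent dots ([R1, §3.2], see also [BK]). The equivalence commutes with parabolic restriction, hence with induction. The simple objects are the graded simple modules with the grading forgotten [KL]. ∎

## 2. The functor $F$.

**2.1.** Fix a word $(i_1,\dots,i_\ell)$. The *content* of $m\in\mathbb R^\ell$ is $\sum m_s\alpha_{i_s}$. For $m\in\mathbb N^\ell$, the strands of the word $\mathbf i^m=i_1^{m_1}\cdots i_\ell^{m_\ell}$ form $\ell$ consecutive *blocks*. Put
$$F_m(N)=\{v\in e(\mathbf i^m)N\mid\tau_kv=0\text{ whenever }k,k+1\text{ lie in one block}\}.$$
Then $F_m(N)=e_mN$, where $e_m$ is a primitive idempotent of the product of the nil-Hecke algebras of the blocks. We raise the degrees in $F_m(N)$ by $\sum_s\binom{m_s}2$. Put
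$$F(N)=\bigoplus_mF_m(N),\qquad H=\bigoplus_{m,n}H_{nm},\qquad H_{nm}=e_nR(\beta)e_m,$$
where $m,n$ have the same content $\beta$. The functor $F$ is exact and takes values in graded $H$-modules. The $m$ such that $F_m(N)\ne0$ are the *weights* of $N$.

**2.2.** Fix $m',m''\in\mathbb N^\ell$, of contents $\beta',\beta''$. In the products below, $x$ runs over the dots of block $s$ of $m'$, and $x'$ runs over the dots of block $t$ of $m''$. Put
$$\zeta=\prod_{s\ge t,\ i_s=i_t}(x-x')^{-1},\qquad D=\zeta\prod_{s\le t,\ i_s=i_t}(x'-x)\prod_{s>t,\ i_s\ne i_t}Q_{i_si_t}(x,x').$$
The dots act nilpotently on a module. Hence on $F_{m'}(N_z)\otimes F_{m''}(N')$ we have
$$D=\epsilon(m',m'')\,z^{\omega(m',m'')}\big(1+O(z^{-1})\big),\tag{a}$$
where
$$\omega(m',m'')=\sum_i\beta'_i\beta''_i-\tfrac12\sum_{s,t}a_{i_si_t}\big(1+\operatorname{sgn}(s-t)\big)m'_sm''_t,$$
$$\epsilon(m',m'')=(-1)^{\sum_{s>t}h_{i_si_t}m'_sm''_t+\sum_{s\le t,\,i_s=i_t}m'_sm''_t}.$$
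A check on basis vectors shows that
$$\omega(m',m'')+\omega(m'',m')\quad\text{and}\quad(-1)^{\omega(m',m'')}\epsilon(m',m'')\epsilon(m'',m')\quad\text{depend only on }\beta',\beta''.\tag{b}$$

Write $\epsilon(m)=\epsilon(m,m)$. For $v\in e(\nu)N$ homogeneous, the parity of $\deg v+\sum_{k>l}h_{\nu_k\nu_l}$ is preserved by the generators of $R(\beta)$. Taking the shift in 2.1 into account, we get for $N$ simple that
$$(-1)^{\deg v}\epsilon(m)\text{ is the same for all nonzero homogeneous }v\in F_m(N)\text{ and all }m.\tag{c}$$

**2.3.** Let $N_1,\dots,N_k$ be modules, for the moment not necessarily finite dimensional or graded. Let $\mathfrak r$ be the product of all differences of two dots belonging to different factors. It is central in the tensor product of the quiver Hecke algebras.

After inverting $\mathfrak r$, put for $v\in\bigotimes_aF_{m^a}(N_a)$
$$J(v)=\sum_w\varphi_w\Big(\prod_{a<b}\zeta_{ab}\,v\Big).$$
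Here $\zeta_{ab}$ is $\zeta$ for the factors $a,b$. The sum is over the shuffles which send block $s$ of each factor into block $s$ of $\sum_am^a$, for all $s$.

For $k=2$ the degree of $J$ is $\omega(m',m'')-\sum_i\beta'_i\beta''_i$. For the translates $(N_a)_{z_a}$ of finite dimensional graded modules, $\mathfrak r$ is invertible once the $z_a-z_b$ are inverted.

**Proposition.** *(a) The map $J:\bigotimes_aF(N_a)\to F(N_1\circ\cdots\circ N_k)$ is an isomorphism after inverting $\mathfrak r$. It is natural and associative.*

*(b) For $k=2$, the operator $J^{-1}\mathsf RJ$ is $D$ followed by the flip.*

*(c) We have $J^{-1}F(N_z\circ N')=U\big(F(N)\otimes F(N')[z]\big)$ for some $\mathbb C[z^{\pm1}]$-linear operator $U$ which preserves the total weight and such that $U-1$ strictly lowers the weight of the second factor.*

*Proof.* The element $\tau_w$ is a combination of the $\varphi_{w'}$ with $w'\le w$. Its leading coefficient is $\pm\prod(x-x')^{-1}$, over the inversions of $w$ between strands of the same colour. Hence the localized convolution is $\bigoplus_w\varphi_w(\bigotimes_aN_a)$, where $w$ runs over the shuffles.

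Consider two adjacent strands of one block. If they come from the same factor, their crossing acts on that factor. Otherwise it acts by $(x_j-x_{j+1})^{-1}(\varphi_j-1)$, and $\varphi_j$ exchanges two summands. This gives the isomorphism in (a). Associativity holds because $\zeta$ is multiplicative in each variable.

In $\mathsf R\varphi_w(v\otimes v')$, the pairs inverted by $w$ cross twice. Such a pair contributes $Q_{i_si_t}(x,x')$ if its colours differ, and $1$ otherwise. This gives (b).

Filter $e(\mathbf i^m)(N_z\circ N')$ by the weight $m''$ which a shuffle assigns to the second factor. This is the Mackey filtration by nil-Hecke submodules. Its layers are induced from $e(\mathbf i^{m'})N_z\otimes e(\mathbf i^{m''})N'$. The image of $e_m$ in a layer is $\tau_w(F_{m'}(N_z)\otimes F_{m''}(N'))$, where $w$ is the longest shuffle of the layer. The leading coefficient of this $\tau_w$ is $\pm\zeta$, whence (c). ∎

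In particular the character $\sum_m\dim F_m(N)\,t^m$ is multiplicative. So the modules killed by $F$ form an ideal for $\circ$.

**2.4.** Apply the proposition to the projective modules $R(\beta)e_m$. We get a map $\Delta$ such that $hJ=J\Delta(h)$ for $h\in H$. The components of $\Delta(h)$ belong to the spaces $(\bigotimes_aH_{n^am^a})[\mathfrak r^{-1}]$. By naturality the same formula holds for all modules.

## 3. Leading terms.

**3.1.** A *diagram* is a matrix $u=(u_{st})$ over $\mathbb N$ such that $u_{st}=0$ if $i_s\ne i_t$. We view it as $u_{st}$ strands of *type* $s\to t$. It has a source $m$ and a target $n$ in $\mathbb N^\ell$.

Let $u^-$ and $u^+$ be the weights obtained by placing each strand in block $\min(s,t)$ and $\max(s,t)$ respectively. Thus $u^-+u^+=m+n$. Put $|u|=\sum u_{st}(s-t)^2$. Define a bilinear form on diagrams by
$$\langle s\to t,\ s'\to t'\rangle=-\tfrac12a_{i_si_{s'}}\max\{0,\ \operatorname{sgn}(s-s')-\operatorname{sgn}(t-t')\}.$$
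The definitions give
$$\langle u,\operatorname{diag}(m'')\rangle=\omega(m-u^-,m'').\tag{a}$$

Let $P_u$ be the ring of polynomials in the dots of $u$ which are symmetric in each type. Let $\mathfrak S_m,\mathfrak S_n$ be the Young subgroups of the blocks. Let $w_u$ be the shortest element of the double coset in $\mathfrak S_n\backslash\mathfrak S_d/\mathfrak S_m$ defined by $u$, where $d$ is the number of strands. Put $\mathfrak S_u=\mathfrak S_n\cap w_u\mathfrak S_mw_u^{-1}$, and let $w'_u$ be the longest of the minimal representatives of $\mathfrak S_n/\mathfrak S_u$. For $p\in P_u$ put
$$[u,p]=\tau_{w'_u}\,p\,\tau_{w_u}e_m.$$

Here the reduced expression of $w_u$ moves the strands of each type together. The crossings of $\mathfrak S_u$ then slide through $p\,\tau_{w_u}$ and kill $e_m$, so $[u,p]\in H_{nm}$. If $u$ is diagonal, $[u,p]$ is multiplication by $p$. On $F(N_z)$ the element $[u,p]$ acts as $[u,p(x+z)]$.

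**3.2. Proposition.** *(a) We have $H_{nm}=\bigoplus_u[u,P_u]$, and $[u,p]$ has degree $\langle u,u\rangle+2\deg p$.*

*(b) Modulo terms in $(\bigotimes_a[u^a,P_{u^a}])[\mathfrak r^{-1}]$ with $\sum_a|u^a|<|u|$, we have*
$$\Delta[u,p]=\sum_{u^1+\dots+u^k=u}\big([u^1,\cdot\,]\otimes\cdots\otimes[u^k,\cdot\,]\big)(p\,\theta),\qquad\theta=\pm\prod(x-x')^{\langle y,y'\rangle}.$$
*The product is over the strands $x$ of $u^a$ and $x'$ of $u^b$ with $a<b$, and $y,y'$ are their types.*

*(c) Modulo the spaces $[u',P_{u'}]$ with $|u'|<|u|$, the element $[u,p]$ belongs to $He_{u^-}H$, and also to $He_{u^+}H$.*

The proof is given in Section 9.

## 4. Faces.

**4.1.** Fix a linear form $\lambda$ on $\mathbb R^\ell$. In this section all modules are good and are not killed by $F$.

The *face* $\bar N$ is the sum of the spaces $F_m(N)$ over the weights $m$ of $N$ which minimize $\lambda$. It is a module over $\bar H=\bigoplus_{\lambda(m)=\lambda(n)}H_{nm}$. A nonzero submodule of $\bar N$ is the face of the submodule of $N$ which it generates. In particular $\bar N$ is simple if $N$ is.

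We say that $N,N'$ are *compatible* if the following conditions hold for both orders of the pair:

- $\omega$ is constant on the pairs of weights of $\bar N$ and $\bar N'$;
- $D=\epsilon z^\omega$ on $\bar N\otimes\bar N'$;
- $J$ maps $\bar N\otimes\bar N'[z]$ onto the face of $N_z\circ N'$.

For good modules $\mathsf R^2$ is, up to sign, a power of $z$. So the first two conditions need only be checked for one order.

**4.2. Lemma.** *Fix an integer $o\le o(N,N')$.*

*(a) Let $m''$ be a weight of $\bar N'$ such that $D=\epsilon z^o$ on $\bar N\otimes\bar N'_n$ for all $n<m''$. Then $\omega(m',m'')\ge o$ for all weights $m'$ of $\bar N$. If equality always holds, then $D=\epsilon z^o$ on $\bar N\otimes\bar N'_{m''}$.*

*(b) If $D=\epsilon z^o$ on $\bar N\otimes\bar N'$, then $N,N'$ are compatible.*

*Proof.* Fix the total weight and order the summands by $m''$. By Proposition 2.3, the matrix of $z^{-o}\mathsf R$ is $U'^{-1}(z^{-o}D)U$, with $U$ upper and $U'$ lower block unitriangular. This matrix has entries in $\mathbb C[z]$.

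Suppose that the first $j-1$ blocks of $z^{-o}D$ are invertible over $\mathbb C[z]$. Then so is the corresponding principal submatrix. The $j$-th block is a Schur complement, so it has no pole. Now (a) follows from 2.2(a).

If all blocks are invertible, Gaussian elimination takes place over $\mathbb C[z]$. Hence $U$ and $U'$ have no pole, which gives (b). ∎

**4.3. Lemma.** *Suppose that $N_a,N_b$ are compatible for all $a<b$, except possibly for $(a,b)=(1,2)$. Let $B$ be the inverse image under $J$ of the face of $(N_1)_{z_1}\circ(N_2)_{z_2}$. Then the inverse image under $J$ of the face of $(N_1)_{z_1}\circ\cdots\circ(N_k)_{z_k}$ is $B\otimes\bar N_3[z_3]\otimes\cdots\otimes\bar N_k[z_k]$.*

*Proof.* Both are finitely generated projective $\mathbb C[z_1,\dots,z_k]$-modules. So it suffices to compare them at the primes of height one. By Proposition 2.3(a) only the primes $(z_a-z_b)$ matter.

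At such a prime, the $R$-matrices and the operators $D$ of all other pairs are invertible. We may therefore assume that the factors $a,b$ are adjacent. Now apply Proposition 2.3(a), treating their product as a single factor. ∎

Thus, for pairwise compatible modules, setting all $z_a=0$ identifies the face of $N_1\circ\cdots\circ N_k$ with $\bar N_1\otimes\cdots\otimes\bar N_k$. The identification is associative and preserves the grading up to a shift. Compatibility passes to products, and to subquotients with the same minimum of $\lambda$.

By 2.4, a tensor product of $\bar H$-linear maps is $\bar H$-linear. By Proposition 2.3(b), so is the *signed flip* $v'\otimes v''\mapsto\epsilon(m',m'')\,v''\otimes v'$.

**4.4. Lemma.** *Let $N,N'$ be compatible. Assume that $\omega(\alpha,m'')=0$ for all $\alpha\in\mathbb Z^\ell\cap\operatorname{Ker}\lambda$ and all weights $m''$ of $\bar N'$. If $W\subseteq\bar N\otimes\bar N'$ is a submodule, then so is $\{v\in\bar N\mid v\otimes\bar N'\subseteq W\}$.*

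*Proof.* Let $v$ be a homogeneous element of this space, of weight $m$. Let $\xi$ be a linear form vanishing on $W$. Suppose that $\xi([u,P_u]v\otimes v')\ne0$ for some diagram $u$ with $[u,P_u]\subseteq\bar H$ and some homogeneous $v'\in\bar N'$ of weight $m''$. Choose $|u|$ minimal, and then $\deg v'$ maximal.

By Proposition 3.2(c), both $u^-$ and $u^+$ are weights of $N$. Since $\lambda(u^-)+\lambda(u^+)=2\lambda(m)$ and $\lambda(m)$ is minimal, we get $\lambda(u^-)=\lambda(m)$. Hence $\langle u,\operatorname{diag}(m'')\rangle=0$ by 3.1(a).

Apply $[u+\operatorname{diag}(m''),p]$ to $v\otimes v'$ in the face of $N_z\circ N'$, and then apply $\xi$. The result lies in $z\mathbb C[z]$, because $v\otimes v'\in W$. By Proposition 3.2(b) and the choice of $u$ and $v'$, it equals
$$\xi\big([u,\ p(x+z,0)\,\theta(x+z,0)]v\otimes v'\big).$$
The polynomials $p(x+z,0)$ span $P_u[z]$ over $\mathbb C[z]$. So
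$$\xi\big([u,\ p'\,\theta(x+z,0)]v\otimes v'\big)\in z\mathbb C[z]\qquad\forall p'\in P_u.$$
But $\theta$ has degree zero, so the constant term of this expression is $\pm\xi([u,p']v\otimes v')$. This is a contradiction. ∎

**4.5. Lemma.** *If $N$ is compatible with itself, then the elements of $\bar H$ of negative degree act by zero on $\bar N$.*

*Proof.* Let $f(h)=\xi(hv)$ be a nonzero matrix coefficient of $\bar N$, with $v$ and $\xi$ homogeneous for weight and degree. Choose $u$ such that $f_u=f([u,\cdot\,])\ne0$, with $|u|$ minimal and then $u$ minimal. The form $f_u$ is supported on the polynomials of one degree $j\ge0$. So $f$ is supported in degree $\langle u,u\rangle+2j$, and it suffices to prove that $\langle u,u\rangle\ge0$.

Let $p\in P_{ku}$ be homogeneous. By Proposition 3.2(b), in the face of $N_{z_1}\circ\cdots\circ N_{z_k}$ we have
$$\Psi(p):=\xi^{\otimes k}\big([ku,p]\,v^{\otimes k}\big)=f_u^{\otimes k}\big((p\,\theta)(x^1+z_1,\dots,x^k+z_k)\big),$$
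where $x^a$ denotes the dots of the $a$-th factor. By Lemma 4.3, $\Psi(p)$ is a polynomial in the $z_a$. It is homogeneous of degree
$$\deg p+\tbinom k2\langle u,u\rangle-kj.$$
So it is enough to find, for each $k$, a polynomial $p$ with $\Psi(p)\ne0$ and with degree bounded linearly in $k$.

The ring $P_u$ is freely generated by the power sums of degree at most $u_{st}$ in the dots of each type $s\to t$. Use them as coordinates on $\mathbb A=\operatorname{Spec}P_u$. Then $f_u$ is a distribution supported at the origin, of some order $n$.

Work over $\mathbb C(z_1,\dots,z_k)$. The same power sums in all the variables $x^a+z_a$ define an affine map $\mathbb A^k\to\mathbb A$, whose linear part is invertible on each factor. The translate of $\theta$ is a unit at the origin of $\mathbb A^k$. Hence the symbol of order $kn$ of the direct image of $\theta f_u^{\otimes k}$ is a nonzero multiple of a product of $k$ nonzero polynomials. In particular it is nonzero.

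So $\Psi(p)\ne0$ for some product $p$ of at most $kn$ of these power sums. This product has degree at most $kn\max u_{st}$. ∎

## 5. The determinantial module.

**5.1.** We now choose the word $(i_1,\dots,i_\ell)$. Fix $\beta\in\mathbb N^I$ and a dominant weight $\Lambda$ such that $\Lambda_i=\langle\Lambda,\alpha_i^\vee\rangle\ge\beta_i$ for all $i$. Let $\mathbf V$ be the simple $\mathfrak g$-module with highest weight vector $v_\Lambda$.

For a reduced expression $w=s_{i_1}\cdots s_{i_\ell}$, the Demazure module $\mathbf V_w=U(\mathfrak n^+)v_{w\Lambda}$ is spanned by the vectors $f^{(m)}v_\Lambda=f_{i_1}^{(m_1)}\cdots f_{i_\ell}^{(m_\ell)}v_\Lambda$ [K, §3.2]. The Demazure modules form a directed family with union $\mathbf V$. Fix $w$ such that $\mathbf V_w$ contains the weight spaces of weight $\Lambda-\beta'$ for all $\beta'\in\mathbb N^I$ with $\beta-\beta'\in\mathbb N^I$. We call these contents $\beta'$ *small*.

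**Proposition.** *There is a real simple module $C$ with the following properties.*

*(a) $F(C)$ is one dimensional. Let $c$ be its weight.*

*(b) If $N$ is good and $F(N)\ne0$, then $F(r_{C,N})$ is invertible, and $o(C,N)=\omega(c,m)$ for all weights $m$ of $N$. Moreover $C,N$ are compatible, for any $\lambda$.*

*(c) If $X$ is simple of small content, then $F(X)\ne0$, and there are a simple module $X^*$ and nonzero morphisms $\mathrm{ev}:X^*\circ X\to C$ and $\mathrm{coev}:C\to X\circ X^*$.*

*Proof.* Let $R^\Lambda$ denote the cyclotomic quotients, the relation being imposed on the last strand. By [KK, Theorem 6.2] their projective modules categorify $\mathbf V$. The class of $R^\Lambda e_m$ is $f^{(m)}v_\Lambda$, and the raising operators remove the first strand. By adjunction $\dim\operatorname{Hom}$ is the Shapovalov form.

Let $\varepsilon_i(X)$ be the largest $n$ such that $e(\nu)X\ne0$ for some word $\nu$ ending with $i^n$. A simple module $X$ is an $R^\Lambda$-module if and only if $\varepsilon_i(X)\le\Lambda_i$ for all $i$ [LV, §2].

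There is exactly one $m$, say $m=c$, such that $f^{(m)}v_\Lambda$ is nonzero of weight $w\Lambda$. Indeed, put $w'=s_{i_1}w$. The only weight of $\mathbf V_{w'}$ in $w\Lambda+\mathbb N\alpha_{i_1}$ is $w'\Lambda$, and we conclude by induction on $\ell$.

Put $C=R^\Lambda e_c$. Its class has norm one and spans its weight space. So $C$ is the only indecomposable projective $R^\Lambda$-module of its content, it is simple, and (a) holds. Every composition factor of $C\circ C$ is an $R^{2\Lambda}$-module, hence is the analogue of $C$ for $2\Lambda$. Since $\dim F(C\circ C)=1$, the module $C$ is real.

We prove (b). A composition factor $K$ of $C\circ L(i)$ other than the head satisfies $\varepsilon_i(K)\le\varepsilon_i(C)$ [KL, §3.2]. It also satisfies $\varepsilon_j(K)\le\varepsilon_j(C)$ for $j\neq i$. So it is an $R^\Lambda$-module. Since $w\Lambda-\alpha_i$ is not a weight of $\mathbf V_w$, we get $F(K)=0$. By 1.4(a) and equality of dimensions, $F(r_{C,L(i)})$ is invertible.

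For $N$ of content $\beta'$ put $o=\sum_i\beta'_i\,o(C,L(i))$. If $N$ is a product of modules $L(i)$, it follows that $z^{-o}\mathsf R$ has no pole on $C_z\circ N$ and that $F$ sends its value at $z=0$ to an isomorphism. By naturality and equality of dimensions, the same holds for all good $N$. Here the operators $U$ of Proposition 2.3(c) are trivial. So $z^{-o}D$ is invertible over $\mathbb C[z]$, and (b) follows from 2.2(a).

We prove (c). The class of the projective cover of $X$ over $R^\Lambda$ lies in $\mathbf V_w$. So this cover is a summand of some $R^\Lambda e_m$, whence $F(X)\ne0$. It is also a summand of a module obtained from $C$ by removing initial strands. That module is self-dual up to a shift, so it contains $X$.

Thus the space of maps from $X$ to the restriction of $C$ to the last strands is a nonzero module for the first strands. Let $X^*$ be a simple submodule of it. Adjunction gives $\mathrm{ev}$, and duality gives $\mathrm{coev}$. ∎

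**5.2.** Let $X$ be simple with $F(X)\ne0$. By 1.4(a) and Proposition 5.1(b), $F$ kills the unique maximal submodule of $C\circ X$. Therefore
$$F(\phi)\text{ is injective for every nonzero morphism }\phi\text{ with source }C\circ X.\tag{a}$$
Also $\bar C\otimes\bar X$ is the face of a simple module. By induction, $\bar C^{\otimes k}\otimes\bar X$ is a simple $\bar H$-module for all $k$.

## 6. The face attached to an endomorphism.

In Sections 6 and 7 we assume that $L_1,L_2,L_3$ are simple, that $L_a\circ L_b$ is simple for $a\ne b$, and that $M=L_1\circ L_2\circ L_3$ is not simple. Thus $r_{L_a,L_b}$ is invertible for $a\neq b$. We apply Section 5 with $\beta$ the content of $M$.

**6.1. Lemma.** *$M$ has a non-scalar endomorphism $\psi$ of degree $\ge0$.*

*Proof.* Among the composition factors $K\langle d\rangle$ of $M$, with $K$ self-dual and $\langle d\rangle$ raising degrees by $d$, choose one with $d$ maximal. By 1.4(b) it embeds in $M$.

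The dual of $M$ is $L_3\circ L_2\circ L_1\simeq M$, up to shifts. So $M$ has a quotient $K\langle d'\rangle$, and $d'\le d$. The composite $M\to K\to M$ has degree $d-d'$. Its image is simple, so it is not a scalar. ∎

**6.2.** Fix $a$ and put $L=L_a$. Let $X$ be the product of the two other modules. It is simple, and $r_{X,L}$ is invertible. We identify $M$ with $X\circ L$ by means of the maps $r_{L_a,L_b}$. Let $\pi:C\circ L\to L'$ be the projection to the head.

For $\phi=1$ and $\phi=\psi$ consider the morphism
$$\pi(\mathrm{ev}\circ1)(1\circ\phi):X^*\circ X\circ L\to L'.$$
After suitable shifts, the two together give a morphism $(X^*\circ X)^{\oplus2}\circ L\to L'$ of degree zero. Let $Z_a$ be the quotient of $(X^*\circ X)^{\oplus2}$ by the largest submodule whose product with $L$ is sent to zero. We obtain a faithful surjective morphism
$$\mu_a:Z_a\circ L\to L'.$$

Let $\iota_1,\iota_\psi:X^*\circ X\to Z_a$ be the two natural maps. Define $\iota_\phi$ by linearity for any homogeneous $\phi\in\mathbb C+\mathbb C\psi$. Put
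$$\eta_\phi=(1\circ\iota_\phi)(\mathrm{coev}\circ1):C\circ X\to X\circ Z_a,\qquad\rho=(1\circ\mathrm{ev})(\mathrm{coev}\circ1):C\circ X\to X\circ C.$$
By construction
$$(1\circ\mu_a)(\eta_\phi\circ1)=(1\circ\pi)(\rho\circ1)(1\circ\phi).\tag{a}$$

Lemma 1.3(a) gives $\rho\ne0$. So $F(\rho)$ and $F(\pi)$ are invertible by 5.2(a). If $\phi\ne0$ then $F(\phi)\ne0$ by Proposition 5.1(c). In that case $\eta_\phi\ne0$ by (a), so $F(\eta_\phi)$ is injective.

**Lemma.** *We have $o(Z_a,L_b)\ge o(C,L_b)$ for all $a,b$.*

*Proof.* Suppose $b\ne a$. Lemma 1.3(b) for $\mu_a$ gives
$$o(Z_a,L_b)+o(L,L_b)\ge o(L',L_b)\ge o(C,L_b)+o(L,L_b).$$
Suppose $b=a$. Lemma 1.3(b) for $\mathrm{ev}$ gives $o(X^*,L)+o(X,L)\ge o(C,L)$, and the left side is at most $o(Z_a,L)$. ∎

**6.3.** Put $Z=Z_1\oplus Z_2\oplus Z_3$. It has the same content as $C$. Since $F(\mu_a)$ is onto, the minimum of any linear form on the weights of $Z_a$ is at most its value at $c$. So $c$ lies in the convex hull of the weights of each $Z_a$.

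Let $\Pi$ be the convex hull of the weights of $Z$. Let $\Phi$ be the face of $\Pi$ which contains $c$ in its relative interior, and let $E$ be the linear span of $\Phi-c$. The elements of $E$ have content zero. By 2.2(b) we have $\omega(\alpha,m)=-\omega(m,\alpha)$ for $\alpha\in E$.

From now on $\lambda$ is a generic linear form whose minimum on $\Pi$ is attained exactly on $\Phi$. Generic means that $\mathbb Z^\ell\cap\operatorname{Ker}\lambda\subseteq E$. Then $\bar Z=\bigoplus_a\bar Z_a$, and the weights of the face of any module lie in one coset of $E$. Put
$$A_a=\bar L_a,\qquad\Gamma=\{m\in\mathbb Z^\ell\mid\omega(E,m)=0\}.$$
Proposition 5.1(b) for $N=Z$ shows that $c\in\Gamma$.

**Proposition.** *The weights of each $A_b$ belong to $\Gamma$. The modules $Z,L_1,L_2,L_3$ are pairwise compatible.*

*Proof.* Put $o=o(C,L_b)$. We show by induction on the weight $m''$ of $A_b$ that $m''\in\Gamma$ and that $D=\epsilon z^o$ on $\bar Z\otimes(A_b)_{m''}$.

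By Lemmas 6.2 and 4.2(a), the linear form $\omega(\cdot,m'')$ is at least $o$ on $\Phi$. By Proposition 5.1(b) it equals $o$ at the interior point $c$. So it is constant on $\Phi$, and Lemma 4.2(a) completes the induction. Hence $Z,L_b$ are compatible by Lemma 4.2(b).

Let $a\ne b$. By the first claim, $\omega$ is constant on the pairs of weights of $A_a$ and $A_b$. Since $r_{L_a,L_b}$ is invertible, the determinant of $z^{-o(L_a,L_b)}D$ has no zero or pole at $z=0$. So the constant is $o(L_a,L_b)$. Lemma 4.2 now applies in the same way. ∎

**6.4.** Fix a basis vector of $\bar C$. The morphism $\mu_a$ induces an $\bar H$-linear map $\bar Z_a\otimes A_a\to\bar C\otimes A_a$, hence a linear map $\bar Z_a\to\operatorname{End}(A_a)$. This map preserves degrees up to a constant shift. A vector of weight $m$ shifts the weights of $A_a$ by $m-c$.

**Proposition.** *(a) If $W\subseteq\bar Z_a$ is a nonzero submodule, then $WA_a=A_a$.*

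*(b) The map $\bar Z_a\to\operatorname{End}(A_a)$ is injective, and the weights of $\bar Z$ belong to $\Gamma$.*

*(c) The module $Z$ is compatible with itself.*

*Proof.* The space $W$ is the face of a nonzero submodule $Z'\subseteq Z_a$. Since $\mu_a$ is faithful and $L'$ is simple, we have $\mu_a(Z'\circ L)=L'$. This gives (a).

The kernel in (b) is a submodule by Lemma 4.4, so it is zero by (a). Hence each weight of $\bar Z_a$ is $c$ plus a difference of two weights of $A_a$. This proves (b). It also shows that $\omega$ is constant on the pairs of weights of $\bar Z$.

Let $B$ be the inverse image under $J$ of the face of $Z_z\circ Z_a$. By Lemma 4.3 the face of $Z_z\circ Z_a\circ L_a$ is $B\otimes A_a$. The map $1\otimes\mu_a$ sends it into $\bar Z\otimes\bar C\otimes A_a[z]$. By (b) this forces $B\subseteq\bar Z\otimes\bar Z_a[z]$. Equality follows from Proposition 2.3(c).

Finally, the operator $D/\epsilon z^\omega$ is natural and multiplicative in the second variable. It equals $1$ for the pairs $(Z,L_a)$ and $(Z,C)$. So its value $D'$ for the pair $(Z,Z_a)$ satisfies $(1\otimes\mu_a)(D'\otimes1)=1\otimes\mu_a$. By (b) we get $D'=1$. ∎

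**6.5.** We now remove some signs. We have $E\cap\mathbb Z^\ell\subseteq\Gamma$. By 2.2(b),
$$\epsilon(m+\alpha)=\epsilon(m)\epsilon(\alpha)\qquad\forall m\in\Gamma,\ \forall\alpha\in E\cap\mathbb Z^\ell.$$
Let $E_0$ be the group of the $\alpha\in E\cap\mathbb Z^\ell$ with $\epsilon(\alpha)=1$. By 2.2(c), an endomorphism of $A_a$ of degree zero shifts weights by elements of $E_0$ only.

The function $\epsilon(m)$ is a quadratic form on the $\mathbb F_2$-vector space $\Gamma/(E_0+2\Gamma)$. Choose a bicharacter $\epsilon'$ of this space with $\epsilon'(m,m)=\epsilon(m)$. The bicharacter $\epsilon\epsilon'$ of $\Gamma$ is alternating. So it equals $\kappa(m',m'')\kappa(m'',m')$ for some bicharacter $\kappa$ with values $\pm1$.

From now on we multiply $J$, on faces, by $\prod_{a<b}\kappa(m^a,m^b)$. The statements above remain true, with $\epsilon'$ in place of $\epsilon$. The sign of the flip now depends only on the weights modulo $E_0$.

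**6.6.** View $\bar Z_a$ as a subspace of $\operatorname{End}(A_a)$, and let $V_a$ be its part of degree zero. Let $\bar\psi$ be the endomorphism of $A_1\otimes A_2\otimes A_3$ induced by $\psi$.

**Proposition.** *$V_a$ is a submodule of $\bar Z_a$. The operator $\bar\psi$ belongs to $V_1\otimes V_2\otimes V_3$ and is not a scalar.*

*Proof.* By Lemma 4.5, the operators of maximal degree in $\bar Z_a$ form a submodule. By Proposition 6.4(a) this degree is zero. So the submodule is $V_a$.

Formula 6.2(a) shows that $\bar\psi$, conjugated by signed flips, belongs to $\operatorname{End}(\bar X)\otimes\bar Z_a$. Hence each multihomogeneous component of $\bar\psi$ has degree $\le0$ on each of the three factors. The total degree is $\ge0$, so all these degrees are zero.

Thus $\bar\psi$ shifts the weight of each factor by elements of $E_0$, and the signs of the flips cancel in the conjugation. So $\bar\psi$ has its $a$-th tensor factor in $V_a$ for each $a$. This means that $\bar\psi\in V_1\otimes V_2\otimes V_3$.

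Suppose that $\bar\psi$ is a scalar $t$. Then $\phi=\psi-t$ is homogeneous and nonzero, and it vanishes on $\bar M$. By 6.2(a) and Proposition 6.4(b), the map $F(\eta_\phi)$ vanishes on $\bar C\otimes\bar X$. But this map is injective by 6.2, a contradiction. ∎

## 7. The group $G$.

**7.1.** Put $V=\bar C\oplus V_1\oplus V_2\oplus V_3$. It is the face of a module which is compatible with itself and with each $L_a$. It is concentrated in one degree, and its weights lie in $c+E_0$. So the ordinary flips of $V^{\otimes k}$ are $\bar H$-linear. Let $H_k$ be the image of $\bar H$ in $\operatorname{End}(V^{\otimes k})$.

**Proposition.** *There is a connected algebraic group $G\subseteq GL(V)$ such that, for all $k$, the algebra $H_k$ is spanned by the $g^{\otimes k}$ with $g\in G$.*

*Proof.* The unital algebra $H_k$ commutes with permutations of the factors, and $H_{k+k'}\subseteq H_k\otimes H_{k'}$ by 2.4. Hence $\mathcal O=\bigoplus_kH_k^*$ is a graded quotient bialgebra of the ring of polynomial functions on $\operatorname{End}(V)$.

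Put $G=\operatorname{Spec}\mathcal O[\det^{-1}]$. It is a closed submonoid scheme of $GL(V)$, hence a subgroup scheme. It is reduced by Cartier's theorem. To prove the claim on $H_k$, it suffices to show that $\det$ is not a zero divisor in $\mathcal O$.

Let $t_{jl}\in\mathcal O$ be the matrix coefficients in a basis $(v_j)$ of $V$. By McCoy's theorem it is enough to show that, if $f_j\in H_k^*$ and $\sum_jf_jt_{jl}=0$ for all $l$, then all $f_j$ vanish.

View $H_k$ as a submodule of a sum of copies of $V^{\otimes k}$. The linear form $\sum_jf_j\otimes v_j^*$ on $H_k\otimes V$ vanishes on the submodule generated by $1\otimes V$. By Lemma 4.4 this submodule is all of $H_k\otimes V$. So the $f_j$ vanish.

It remains to prove that $G$ is connected. It contains the scalars. It also contains the image of the torus $(\mathbb C^\times)^\ell$ acting through the weights, because the $e_m$ belong to $\bar H$.

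Let $T$ be a simple $G/G^\circ$-module. For $n$ large, $T'=(T\oplus\mathbb C)\otimes\det^n$ is an $H_k$-module with $k=n\dim V$. So it is a subquotient of a sum of copies of $V^{\otimes k}$, and it has a single weight $m$.

Let $u$ be a non-diagonal diagram from $m$ to $m$. Then $u^\pm\ne m$, and $\lambda(u^\pm)\le\lambda(m)$ for at least one sign. For this sign, $e_mHe_{u^\pm}He_m$ acts by zero on $T'$. By Proposition 3.2(c) and induction on $|u|$, the algebra $H_{mm}$ acts on $T'$ through polynomials in the dots.

Those of positive degree act by zero, since $V^{\otimes k}$ is concentrated in one degree. So $G$ acts on $T'$ by scalars, and $T$ is trivial. ∎

**7.2.** Let $\mathcal E_a\subseteq\operatorname{End}(A_a)$ be the unital algebra generated by $V_a$. For a nonempty subset $S\subseteq\{1,2,3\}$ put $A_S=\bigotimes_{a\in S}A_a$ and $\mathcal E_S=\bigotimes_{a\in S}\mathcal E_a$.

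**Proposition.** *The group $G$ acts algebraically on each $\mathcal E_a$ by algebra automorphisms, with the following properties.*

*(a) If $|S|\le2$ and $Y\subseteq\mathcal E_S$ is a nonzero $G$-stable subspace, then $YA_S=A_S$.*

*(b) The element $\bar\psi\in\mathcal E_1\otimes\mathcal E_2\otimes\mathcal E_3$ is $G$-invariant.*

*Proof.* Put $V_S=\bar C\oplus\bigoplus_{a\in S}V_a$. Let $\bar C$ act on $A_S$ by scalars, and let $V_a$ act on the factor $A_a$. The resulting map $V_S\otimes A_S\to\bar C\otimes A_S$ is $\bar H$-linear. Indeed, it is obtained by moving $V_a$ next to $A_a$, applying $\mu_a$, and moving $\bar C$ back. The signs cancel by 6.5.

Iterating, we get an $\bar H$-linear map $V_S^{\otimes k}\otimes A_S\to\bar C^{\otimes k}\otimes A_S$. It corresponds to
$$p_k:V_S^{\otimes k}\to\mathcal E_S,\qquad v_1\otimes\cdots\otimes v_k\mapsto v_1\cdots v_k.$$
The map $p_k$ is onto for $k$ large. Its kernel is a submodule by Lemma 4.4, hence is $G$-stable.

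Twist the action of $G$ on $V$ by the inverse of its character on $\bar C$, and transport it to $\operatorname{Im}p_k$. Since $\bar C$ is now fixed, these actions agree as $k$ and $S$ vary. They are compatible with products. This defines the action on the $\mathcal E_a$, and the action on $\mathcal E_S$ is the diagonal one.

In (a), the space $p_k^{-1}(Y)$ is an $\bar H$-submodule by Proposition 7.1. So for $k$ large $\bar C^{\otimes k}\otimes YA_S$ is a nonzero submodule of $\bar C^{\otimes k}\otimes A_S$. The latter is simple by 5.2, because $A_S$ is the face of a simple module.

For (b), note that $1\otimes\bar\psi$ is an $\bar H$-linear endomorphism of $\bar C^{\otimes3}\otimes A_{\{1,2,3\}}$. By Lemma 4.4 the space
$$\{(v,t)\in V^{\otimes3}\oplus\bar C^{\otimes3}\mid p_3(v)=t\bar\psi\}$$
is a submodule, hence is $G$-stable. By Proposition 6.6 it contains a pair with $t\ne0$. ∎

## 8. Proof of Theorem 1.5.

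The simplicity of a product does not depend on the order of the factors, and it passes to subproducts by exactness. So the condition is necessary.

For the converse we argue by induction on $r$. The three modules $L_1$, $L_2$ and $L_3\circ\cdots\circ L_r$ are then simple, with simple pairwise products. We may thus assume that $r=3$. Suppose that the product is not simple, so that Sections 6 and 7 apply.

The radical of $\mathcal E_a$ is $G$-stable and nilpotent, so it is zero by Proposition 7.2(a). The central idempotents of $\mathcal E_a$ are fixed by the connected group $G$. By the same proposition they are $0$ and $1$. Hence $\mathcal E_a=\operatorname{End}(T_a)$ for some vector space $T_a$.

The Lie algebra of $G$ acts on each $\mathcal E_a$ by inner derivations. Let $\mathfrak s$ be its image in $\bigoplus_a\mathfrak{sl}(T_a)$. If $T'\subsetneq T_a$ were a nonzero $\mathfrak s$-submodule, then $Y=\operatorname{Hom}(T_a,T')$ would contradict Proposition 7.2(a). So each $T_a$ is a simple $\mathfrak s$-module. Therefore $\mathfrak s$ is reductive. Its centre acts by scalars of trace zero, so $\mathfrak s$ is semisimple.

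Let $a\ne b$. By Proposition 7.2(a), every nonzero $G$-invariant element of $\mathcal E_a\otimes\mathcal E_b$ is invertible. Hence all invariant elements are scalars.

Suppose that a simple ideal of $\mathfrak s$ acts nontrivially on both $T_a$ and $T_b$. Its Casimir tensor is then a nonzero invariant element of $\mathfrak{sl}(T_a)\otimes\mathfrak{sl}(T_b)$. This element is not a scalar, which is impossible.

So each simple ideal of $\mathfrak s$ acts nontrivially on only one $T_a$. It follows that $T_1\otimes T_2\otimes T_3$ is a simple $\mathfrak s$-module. By Proposition 7.2(b) and Schur's lemma, $\bar\psi$ is a scalar. This contradicts Proposition 6.6. ∎

## 9. Proof of Proposition 3.2.

**9.1.** Filter $e(\mathbf i^n)R(\beta)e_m$ by double cosets. By the basis theorem, the layer of $u$ is induced from the polynomial representation of the nil-Hecke algebra of $\mathfrak S_u$ to the nil-Hecke algebra of $\mathfrak S_n$. The image of $e_n$ in this layer is $[u,P_u]$. This gives the decomposition in (a).

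With the shifts of 2.1, a pair of strands of types $y=(s\to t)$ and $y'=(s'\to t')$ contributes
$$-\tfrac12a_{i_si_{s'}}\,|\operatorname{sgn}(s-s')-\operatorname{sgn}(t-t')|=\langle y,y'\rangle+\langle y',y\rangle$$
to the degree of $[u,1]$. Since $\langle y,y\rangle=0$, claim (a) follows.

**9.2.** Write $u'\preceq u$ for the Bruhat order of double cosets. It is generated by uncrossing two strands. This operation strictly decreases $|u|$, by the rearrangement inequality. It also preserves the property that no strand moves to the right, and the property that no strand moves to the left.

Consider the *generic module* $L(\nu_1)_{x_1}\circ\cdots\circ L(\nu_d)_{x_d}$ over $\mathbb C(x_1,\dots,x_d)$. By Proposition 2.3(a), $J$ gives a basis of its image under $F$. This basis is indexed by the colour-preserving maps $\sigma$ from $\{1,\dots,d\}$ to the blocks. The matrix entry from $\sigma$ to $\sigma'$ has a diagram, whose strands are $y_j=(\sigma(j)\to\sigma'(j))$.

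**Lemma.** *The entries of $[u,p]$ with diagram $u'$ vanish unless $u'\preceq u$. The entries with diagram $u$ are*
$$p\prod_{j<l}\pm(x_j-x_l)^{\langle y_j,y_l\rangle},$$
*where each sign depends only on $(y_j,y_l)$.*

*Proof.* Expand the crossings in terms of the intertwiners. The first claim follows at once.

For the second, read the coefficient of an ordering of the strands in which each target block is sorted by decreasing source. Only the leading term $\varphi_{w'_uw_u}$ contributes to it. So the entry is $p$ times a product over pairs of strands, coming from the crossings of $w'_uw_u$ and from the factors $\zeta$ of $\sigma$ and $\sigma'$.

Let $j<l$, with $y_j=(s\to t)$ and $y_l=(s'\to t')$. If the colours differ, the factor is $Q_{i_si_{s'}}(x_j,x_l)$ when $s>s'$ and $t<t'$, and it is $1$ otherwise. If the colours agree, the factor is $\pm(x_j-x_l)^n$ with
$$n=\mathbf 1_{t\ge t'}-\mathbf 1_{s\ge s'}-\mathbf 1_{s<s',\,t\ge t'}-\mathbf 1_{s>s',\,t\le t'}.$$
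In both cases the exponent is $\langle y_j,y_l\rangle$. ∎

**9.3.** By associativity of $J$, the entries of $\Delta[u,p]$ on a tensor product of generic modules are entries of $[u,p]$ on a generic module. By the lemma, the difference of the two sides of (b) has nonzero entries only at tuples of diagrams with $\sum_a|u^a|<|u|$.

Expand this difference according to (a). By the lemma again, a term with $\sum_a|u^a|$ maximal gives a nonzero entry at its own tuple. Claim (b) follows.

**9.4.** We prove (c) for $u^-$. The case of $u^+$ is symmetric. Cut each strand $s\to t$ of $u$ at the block $\min(s,t)$. This gives a diagram $u^1$ from $m$ to $u^-$ and a diagram $u^2$ from $u^-$ to $n$, with $|u^1|+|u^2|=|u|$.

In an entry of $[u^2,p_2][u^1,p_1]$, each strand follows a path $s\to r\to t$ with $r\le s$ and $r\le t$, by 9.2. We have
$$(s-t)^2\le(s-r)^2+(t-r)^2,$$
with equality only if $r=\min(s,t)$. So the diagram $u'$ of a nonzero entry satisfies $|u'|<|u|$ or $u'=u$. In the second case the intermediate blocks are determined, and the entry is the product of an entry with diagram $u^1$ and an entry with diagram $u^2$.

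For any two such strands, the sequence $\operatorname{sgn}(s-s')$, $\operatorname{sgn}(r-r')$, $\operatorname{sgn}(t-t')$ is monotone. Hence the exponents of Lemma 9.2 for $u^1$ and $u^2$ add up to those for $u$. As in 9.3, we conclude that
$$[u^2,p_2][u^1,p_1]\in\pm[u,p_1p_2]+\sum_{|u'|<|u|}[u',P_{u'}].$$

It remains to see that the products $p_1p_2$ span $P_u$. The power sums of each non-diagonal type belong to $P_{u^1}$ or to $P_{u^2}$. A power sum of type $s\to s$ of $u$ is the corresponding power sum of $u^1$, minus those of the types $s\to t$ with $t>s$. So $P_{u^1}$ and $P_{u^2}$ generate $P_u$. ∎

## References

[B] Berenstein, A.: Group-like elements in quantum groups, and Feigin's conjecture. *Preprint*, q-alg/9605016.

[BK] Brundan, J., Kleshchev, A.: Blocks of cyclotomic Hecke algebras and Khovanov–Lauda algebras. *Invent. Math.*, **178** (2009), 451–484.

[BZ] Berenstein, A., Zelevinsky, A.: String bases for quantum groups of type $A_r$. *Adv. Soviet Math.*, **16** (1993), 51–89.

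[GM] Gurevich, M., Mínguez, A.: Cyclic representations of general linear $p$-adic groups. *J. Algebra*, **585** (2021), 25–35.

[GTW] Gautam, S., Toledano Laredo, V., Wendlandt, C.: The meromorphic $R$-matrix of the Yangian. *Progr. Math.*, **340** (2021), 201–269.

[H] Hernandez, D.: Simple tensor products. *Invent. Math.*, **181** (2010), 649–675.

[HL] Hernandez, D., Leclerc, B.: Quantum Grothendieck rings and derived Hall algebras. *J. Reine Angew. Math.*, **701** (2015), 77–126.

[K] Kashiwara, M.: The crystal base and Littelmann's refined Demazure character formula. *Duke Math. J.*, **71** (1993), 839–858.

[KK] Kang, S.-J., Kashiwara, M.: Categorification of highest weight modules via Khovanov–Lauda–Rouquier algebras. *Invent. Math.*, **190** (2012), 699–742.

[KKK] Kang, S.-J., Kashiwara, M., Kim, M.: Symmetric quiver Hecke algebras and $R$-matrices of quantum affine algebras. *Invent. Math.*, **211** (2018), 591–685.

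[KKKO] Kang, S.-J., Kashiwara, M., Kim, M., Oh, S.-j.: Simplicity of heads and socles of tensor products. *Compos. Math.*, **151** (2015), 377–396.

[KKOP1] Kashiwara, M., Kim, M., Oh, S.-j., Park, E.: Localizations for quiver Hecke algebras. *Pure Appl. Math. Q.*, **17** (2021), 1465–1548.

[KKOP2] Kashiwara, M., Kim, M., Oh, S.-j., Park, E.: Localizations for quiver Hecke algebras II. *Proc. London Math. Soc.*, **127** (2023), 1134–1184.

[KL] Khovanov, M., Lauda, A.: A diagrammatic approach to categorification of quantum groups I. *Represent. Theory*, **13** (2009), 309–347; II. *Trans. Amer. Math. Soc.*, **363** (2011), 2685–2700.

[KLMS] Khovanov, M., Lauda, A., Mackaay, M., Stošić, M.: Extended graphical calculus for categorified quantum $\mathfrak{sl}(2)$. *Mem. Amer. Math. Soc.*, **219** (2012).

[L] Leclerc, B.: Imaginary vectors in the dual canonical basis of $U_q(\mathfrak n)$. *Transform. Groups*, **8** (2003), 95–104.

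[LV] Lauda, A., Vazirani, M.: Crystals from categorified quantum groups. *Adv. Math.*, **228** (2011), 803–861.

[R1] Rouquier, R.: 2-Kac–Moody algebras. *Preprint*, arXiv:0812.5023.

[R2] Rouquier, R.: Quiver Hecke algebras and 2-Lie algebras. *Algebra Colloq.*, **19** (2012), 359–410.

[VV] Varagnolo, M., Vasserot, E.: Canonical bases and KLR-algebras. *J. Reine Angew. Math.*, **659** (2011), 67–100.
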